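\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section} \numberwithin{thm}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Optimal Sobolev bounds and infinite mass solutions]
{Optimal time-uniform Sobolev bounds and infinite mass global solutions
of cubic NLS on $\mathbb{R}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the defocusing cubic Schr\"odinger equation on
$\R^2$ satisfy
$\sup_t\|u(t)\|_{\dot H^s}\lesssim(1+\|u_0\|_{L^2})^{s}\|u_0\|_{\dot H^s}$
for $\frac47<s<1$, and that the power is optimal. For $0<s\le\frac47$ we
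obtain every power larger than $\frac43(1-s)$. We also prove global
well-posedness and scattering for all data in $B^0_{2,q}(\R^2)$, $2\le q<8$.
Both results come from an almost conservation law that holds for all time.
Two difficulties arise. The low frequencies are too massive for the high
frequencies to stay close to free waves; we deal with this by density-flux
identities and a normal form. The Morawetz estimate loses large powers of the
mass; we remove them by a finite induction on frequency.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the initial value problem
\begin{equation}\label{NLS}
iu_t+\Delta u=F(u):=|u|^2u,\qquad u(0)=u_0,
\end{equation}
on $\R^2$, understood through the Duhamel formula. Smooth solutions conserve
the mass $\int|u|^2dx$ and the energy $\int e(u)\,dx$, where
\[
e(u):=|\nabla u|^2+\tfrac12|u|^4 .
\]
The scaling $u\mapsto\lambda^{-1}u(t/\lambda^2,x/\lambda)$ preserves the
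equation and the mass. The local theory in $H^s$, $s\ge0$, is in \cite{CW}.

Global solutions below the energy space were first constructed by Bourgain
\cite{Bo}, for $s>\frac35$. The $I$-method \cite{CKSTT1,CKSTT2,FG,CGT} lowered
the threshold to $\frac25$. Colliander and Roy \cite{CR} reached $s>\frac13$,
with the bound
\begin{equation}\label{CRbound}
\|u(T)\|_{H^s}^2\le C(\|u_0\|_{H^s})\,T^{\frac{1-s}{3s-1}+},
\end{equation}
and Dodson \cite{D1} reached $s>\frac14$. Scattering in $L^2$ was proved in
\cite{KTV} for radial data and by Dodson \cite{D2} in general. Wang \cite{W1}
has recently given a direct proof. These theorems replace \eqref{CRbound} by a
bound that is uniform in time, but they do not say how it grows with the data.
They also require finite mass. In the larger space $\dot B^0_{2,\infty}$,
Planchon \cite{P} treated small data.

Our first result gives the exact rate of growth when $s>\frac47$.

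\begin{thm}\label{T1}
Let $0<s<1$. Put $\gamma=s$ if $s>\frac47$, and let $\gamma$ be any number
larger than $\frac43(1-s)$ if $s\le\frac47$. Then for all $u_0\in H^s(\R^2)$
\begin{equation}\label{main}
\sup_{t\in\R}\|u(t)\|_{\dot H^s}\le
C_{s,\gamma}\,(1+\|u_0\|_{L^2})^{\gamma}\,\|u_0\|_{\dot H^s}.
\end{equation}
For every $s\in(0,1)$, \eqref{main} is false for all exponents $\gamma<s$.
\end{thm}

The second result lowers the regularity past $L^2$. The space $B^0_{2,q}$
consists of the distributions whose inhomogeneous Littlewood--Paley pieces have
$L^2$ norms in $\ell^q$. For $q>2$ it is strictly larger than $L^2$. The
solution space $X^q(I)\subset C(I;B^0_{2,q})$ is defined in Section~\ref{S2}.

\begin{thm}\label{T2}
Let $2\le q<8$ and $u_0\in B^0_{2,q}(\R^2)$. Then \eqref{NLS} has a global
solution $u\in X^q(\R)$. On every compact interval $I\ni0$ it is unique in
$X^q(I)$ and depends continuously on $u_0$. Moreover $e^{-it\Delta}u(t)$
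converges in $B^0_{2,q}$ as $t\to\pm\infty$.
\end{thm}

These ranges may not be the full truth. If the exponent $6$ in
Proposition~\ref{ACL} below could be taken arbitrarily large, the same
deductions would give $\gamma=s$ for all $s>\frac12$, and Theorem~\ref{T2} for
all $q<\infty$. We have not been able to prove this. For $s\le\frac47$ we only
know that the best exponent lies between $s$ and $\frac43(1-s)$.

We fix some notation. The letters $K,L,H,N$ denote powers of $2$. So does $B$,
a large absolute constant specified in Section~\ref{Sbil}. We write $\|f\|_r$
for the $L^r(\R^2)$ norm, $\|f\|_{r,I}$ for the $L^r(I\times\R^2)$ norm, and
$f^y=f(\cdot+y)$. The \emph{spectrum} of $f$ is the support of its spatial
Fourier transform. Let $\chi$ be smooth, radial and nonincreasing, with
$\chi=1$ for $|\xi|\le1$ and $\chi=0$ for $|\xi|\ge2$. Let $P_{\le L}$ have
symbol $\chi(\xi/L)$, and put
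\[
P_L=P_{\le L}-P_{\le L/2},\quad P_{>L}=1-P_{\le L},\quad
u_{\le L}=P_{\le L}u,\quad u_L=P_Lu .
\]
A \emph{multiplier at scale $L$} has symbol $m(\xi/L)$ for a fixed
$m\in C_c^\infty$. A \emph{smooth solution} is one in $C(\R;H^k)$ for all $k$.
Our modified energies are
\[
E_L(t):=\int e(u_{\le L}(t))\,dx .
\]

Here is the plan of the paper. Section~\ref{S2} recalls the $L^2$ theory, and
Section~\ref{S3} the local conservation laws and the identity of Planchon and
Vega \cite{PV}. In Section~\ref{S4} we state the almost conservation law and
deduce Theorem~\ref{T1}. Theorem~\ref{T2} is deduced in Section~\ref{S5}. The
almost conservation law is proved in Section~\ref{S6}, where the two
difficulties appear.

Suppose that $u_{\le1}$ has energy $\eps^2$ and mass $M$. A wave of frequency
$\sim1$ and mass $\eps^2$ crosses the slower part of $u_{\le1}$ only once. As a
result their product has squared $L^2_{t,x}$ norm $O(D\eps^2)$, where
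$D=M^{1/2}\eps$. If $D$ is small, the wave is almost free. The first difficulty
is that we need $D$ almost as large as $\eps^{-2}$. After a normal form, we show
that every relevant error term contains at most one product of this bad size.
The variation of the energy is then $O(D^{1/2}\eps^3)$, which is much less than
$\eps^2$.

The second difficulty is that the estimates at one frequency call for estimates
at lower frequencies. This descent has to be stopped by a Morawetz estimate,
which loses a power of $M$. However, each step back up gains a small power of
$\eps$, so finitely many steps remove the loss.

Several ideas come from earlier work. The induction on frequency goes back to
the long-time Strichartz estimates of \cite{D2}. Density-flux identities with
frequency envelopes and normal form corrections are central in \cite{IT}.
Modified energy estimates uniform in time are proved in \cite{W1}, and Step~2 of
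Section~\ref{Scrude} is close to an argument there. The pairing of a low
frequency energy density with a high frequency wave is used in \cite{SZ,W2}.
What is added here is the dependence on the mass, and its consequences.

\section{Summary of \cite{D2,TVZ,HHK}}\label{S2}

The next two propositions are not used in Section~\ref{S6}.

\begin{prop}[Scattering in $L^2$ \cite{D2}]\label{Dod}
There is a nondecreasing function $C_*$ such that every $u_0\in L^2$ generates a
unique solution $u\in C(\R;L^2)$ with $\|u\|_{4,\R}\le C_*(\|u_0\|_2)$. Moreover
$e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\pm\infty$.
\end{prop}

\begin{prop}[Stability \cite{TVZ}]\label{Stab}
For $R,\eps>0$ there is $\delta>0$ with the following property. Let
$i\tilde u_t+\Delta\tilde u=F(\tilde u)+G$ on $I\ni t_0$, with
$\sup_I\|\tilde u\|_2+\|\tilde u\|_{4,I}\le R$. If $u$ is an $L^2$ solution of
\eqref{NLS} and $\|G\|_{4/3,I}+\|u(t_0)-\tilde u(t_0)\|_2\le\delta$, then
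$\sup_I\|u-\tilde u\|_2+\|u-\tilde u\|_{4,I}\le\eps$.
\end{prop}

For continuous $v:I\to L^2$ put
\[
\|v\|_{V(I)}^2=\sup_I\|v\|_2^2+\sup_{t_0<t_1<\dots}\sum_j
\|e^{-it_{j+1}\Delta}v(t_{j+1})-e^{-it_j\Delta}v(t_j)\|_2^2 .
\]
Let $\Pi_1=P_{\le1}$, and $\Pi_L=P_L$ for $L\ge2$. The norms of $B^0_{2,q}$,
$X^q(I)$ and $Y^q(I)$ are the $\ell^q$ norms, over $L\ge1$, of $\|\Pi_Lu\|_2$,
$\|\Pi_Lu\|_{V(I)}$ and $\|\Pi_Lu\|_{4,I}$ respectively. The following facts are
standard \cite{HHK}.

\begin{lem}\label{Vlem}
We have
\begin{equation}\label{V4}
\|v\|_{4,I}^4\lesssim \sup_I\|v\|_2^2\ \|v\|_{V(I)}^2 .
\end{equation}
If $v$ has spectrum in $|\xi|\lesssim K$ and $\tilde v$ in $|\xi|\sim H$, with
$K\le H$, then
\begin{equation}\label{V2}
\|v\tilde v\|_{2,I}\lesssim(K/H)^{1/4}\|v\|_{V(I)}\|\tilde v\|_{V(I)} .
\end{equation}
\end{lem}

\begin{proof}
We may assume that $I$ is compact. Let $r=\sup_I\|v\|_2$. Approximate $v$ by a
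free wave, restarted whenever $e^{-it\Delta}v$ has moved by $2^{-n}r$.
Differences of consecutive approximations give $v=\sum_{n\ge0}d_n$, where $d_n$
is piecewise free, with $O(4^nr^{-2}\|v\|_V^2)$ pieces of norm $O(2^{-n}r)$.
The Strichartz estimate gives $\|d_n\|_{4,I}^4\lesssim4^{-n}r^2\|v\|_V^2$, and
\eqref{V4} follows. The bilinear estimate of \cite{Bo} states that a product of
free waves with the spectra in \eqref{V2} has $L^2_{t,x}$ norm
$O((K/H)^{1/2})$ times the product of the norms of the data. Hence
\[
\|d_n\tilde d_{n'}\|_{2,I}\lesssim
\min\{(K/H)^{1/2},2^{-(n+n')/2}\}\|v\|_V\|\tilde v\|_V ,
\]
and we sum the geometric mean of the two bounds.
\end{proof}

We estimate $V$ norms as follows. Suppose that $iv_t+\Delta v=G$, and that
\begin{equation}\label{dual}
\Big|\int_{I'}\!\int G\,\overline{e^{it\Delta}f}\,dx\,dt\Big|\le
\sum_j\theta_j\|G_j\|_{2,I'}\qquad(\|f\|_2\le1,\ I'\subset I).
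\end{equation}
Then by duality and Minkowski's inequality
$\|v\|_{V(I)}\lesssim\inf_I\|v\|_2+\sum_j\theta_j\|G_j\|_{2,I}$. The sum over
$j$ may also be an integral.

\section{Summary of \cite{PV}}\label{S3}

Let $f$ be a smooth solution of $if_t+\Delta f=\iota F(f)+G$, with
$\iota\in\{0,1\}$. Put $p=\im(\bar f\nabla f)$ and $\Xi=i(\Delta f-F(f))$. Direct
computation gives the following laws, the last one for $\iota=1$:
\begin{align}
\partial_t|f|^2+2\nabla\cdot p&=S^m:=2\im(\bar fG),\label{mass}\\
\partial_tp_j+2\nabla\cdot\re(\partial_j\bar f\,\nabla f)
+\tfrac12\partial_j(\iota|f|^4-\Delta|f|^2)
&=S^p_j:=\re(\bar G\partial_jf-\bar f\partial_jG),\label{mom}\\
\partial_te(f)-2\nabla\cdot\re(\bar\Xi\nabla f)
&=S^e:=-2\re(\bar G\Xi)+2\nabla\cdot\re(i\bar G\nabla f).\label{en}
\end{align}
We call $S^m,S^p,S^e$ the \emph{sources} of $f$. A \emph{weight at scale $L$} is
a function $\beta(t,x)$ with $|\beta|\le1$ and spectrum in $|\xi|\le L/B$.

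Fix an even function $\omega$ on $\R$ with $\omega(r)\sim\jap r^{-2}$,
$|\omega'|\lesssim\omega$ and spectrum in $[-\frac12,\frac12]$. For instance,
convolve $\jap r^{-2}$ with the square of a real, even, band-limited Schwartz
function. Put
\[
k_L(r)=\tfrac LB\,\omega\big(\tfrac{Lr}B\big)^2\sim L\jap{Lr}^{-4},
\qquad \Gamma_L(r)=\int_{-\infty}^rk_L .
\]
The function $\Gamma_L$ is bounded and has spectrum in $[-L/B,L/B]$.

\begin{prop}[Bilinear virial estimate \cite{PV}]\label{PV}
Let $f,\tilde f$ solve equations of the above form on $I$, with spectra in
$|\xi|\lesssim L$ and masses $O(\mu)$. Suppose that the sources of each of them
satisfy
\[
\Big|\int_I\!\int\beta S^m\Big|+L^{-1}\Big|\int_I\!\int\beta S^p\Big|\lesssim\mu
\]
for all weights $\beta$ at scale $L$. Then for all $y\in\R^2$
\[
\big\|\nabla\big(f\,\overline{\tilde f^{\,y}}\big)\big\|_{2,I}
\lesssim L\jap{Ly}^2\mu .
\]
\end{prop}

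\begin{proof}
Put $\Psi(x,z)=f(x)\overline{\tilde f(z)}$ and
\[
\Phi=\iint\Gamma_L(x_1-z_1)\big(p_1(x)|\tilde f(z)|^2-|f(x)|^2\tilde p_1(z)\big)
\,dx\,dz=O(L\mu^2).
\]
By \eqref{mass}, \eqref{mom} and integration by parts, $\Phi'$ equals
\[
\iint k_L(x_1-z_1)\Big(2|(\partial_{x_1}+\partial_{z_1})\Psi|^2
+\tfrac\iota2|f(x)|^4|\tilde f(z)|^2
+\tfrac{\tilde\iota}2|f(x)|^2|\tilde f(z)|^4\Big)dx\,dz
\]
plus four terms with sources. In each of these we integrate first in the
variable that does not carry the source. This produces a weight at scale $L$,
times $O(\mu)$ in front of $S^p$ and $O(L\mu)$ in front of $S^m$. Using both
coordinate directions, we find that $\Theta=(\nabla_x+\nabla_z)\Psi$ satisfies
\[
\int_I\iint\jap{L(x-z)}^{-4}|\Theta|^2\,dx\,dz\,dt\lesssim\mu^2 .
\]
Since $\Theta$ has spectrum in a ball of radius $O(L)$, $|\Theta(x,x+y)|^2$ is
bounded by a rapidly decaying average of $|\Theta|^2$ at scale $1/L$ around
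$(x,x+y)$. Integrating in $x$ and $t$ gives the result.
\end{proof}

\section{Proof of the Sobolev bounds}\label{S4}

Both theorems rest on the following statement, proved in Section~\ref{S6}.

\begin{prop}[Almost conservation law for all time]\label{ACL}
For $0<\eta<1$ there is $\eps_0\in(0,1)$ with the following property. Let
$(c_L)_{L\ge N}$ satisfy $0<c_L\le\eps_0$ and
$2^{-1/10}\le c_{2L}/c_L\le2^{1/10}$. Put
\[
\eps=c_N,\qquad M=\eps^{-6+2\eta},\qquad D=M^{1/2}\eps=\eps^{-2+\eta}.
\]
Let $u$ be a smooth solution with $\|u_{\le N}(0)\|_2^2\le M$ and
$E_L(0)\le L^2c_L^2$ for all $L\ge N$. Then for all $t\in\R$ and $L\ge N$
\[
\|u_{\le N}(t)\|_2^2\le2M,\qquad E_L(t)\le2L^2c_L^2,\qquad
\|u_L\|_{V(\R)}\lesssim_\eta c_L(1+DN/L).
\]
\end{prop}

We deduce Theorem~\ref{T1} in four steps.

\begin{enumerate}
\item \textbf{Scaling}. By Propositions~\ref{Dod} and \ref{Stab} and Fatou's
lemma, it suffices to treat smooth solutions. Since \eqref{main} is scale
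invariant, we assume $\|u_0\|_{\dot H^s}=1$. Put $M_0=1+\|u_0\|_2^2$ and
\[
\nu=\max\Big\{\frac{2s-1}{1-s},\frac1{3-\eta}\Big\}.
\]
We fix $\eta$ so small that $(1-s)(1+\nu)\le\gamma$. This is possible because
$s>\frac43(1-s)$ when $s>\frac47$.

\item \textbf{Choice of the cutoff}. By the embedding
$\dot H^{1/2}\subset L^4$ and interpolation,
\begin{equation}\label{pot}
\|P_{\le L}u_0\|_4^4\lesssim
\begin{cases}M_0^{2-1/s},&s\ge\frac12,\\ L^{2-4s},&s<\frac12.\end{cases}
\end{equation}
If $L^{2s}\ge M_0^\nu$, then $L\ge1$ and $L^{2-2s}\ge M_0^{2-1/s}$. Hence
$E_L(0)\le C_1L^{2-2s}$ for such $L$, with $C_1=C_1(s)\ge1$. Let $N_0$ be the
least power of $2$ with $N_0^{2s}\ge C_1\eps_0^{-2}M_0^\nu$. For $N\ge N_0$ put
\[
\eps_N^2=\sup_{L\ge N}L^{-2}E_L(0)\le C_1N^{-2s}\le\eps_0^2M_0^{-\nu}.
\]
Then $M_0\le\eps_N^{-6+2\eta}$. Proposition~\ref{ACL}, with the constant
sequence $c_L=\eps_N$, gives $E_N(t)\le2N^2\eps_N^2$ for all $t$ and all
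$N\ge N_0$.

\item \textbf{Accounting}. We have $\|u_N\|_2^2\lesssim N^{-2}E_{2N}$. So by
Plancherel's theorem and \eqref{pot},
\[
\|P_{>N_0}u(t)\|_{\dot H^s}^2\lesssim\sum_{N\ge N_0}N^{2s}\eps_N^2
\lesssim\sum_{L\ge N_0}L^{2s-2}E_L(0)\lesssim1 .
\]
By interpolation and conservation of mass,
\[
\|u_{\le N_0}(t)\|_{\dot H^s}^2\lesssim M_0^{1-s}E_{N_0}(t)^s
\lesssim M_0^{1-s}N_0^{2s(1-s)}\lesssim M_0^{(1-s)(1+\nu)}\le M_0^\gamma .
\]
This proves \eqref{main}.

\item \textbf{Optimality}. Take $u_0=Re^{-|x|^2}$ with $R\ge1$. The
pseudoconformal law \cite{Caz} reads
\[
\|(x+2it\nabla)u\|_2^2+2t^2\|u\|_4^4=\|xu_0\|_2^2 .
\]
By H\"older's inequality, $\int_{|x|\le2\rho t}|u|^2dx\lesssim\rho R$ for all
$\rho,t>0$. Let $u_+$ be the limit of $e^{-it\Delta}u(t)$ as $t\to+\infty$. By
the asymptotics of the free flow, the last integral converges to the mass of
$u_+$ at frequencies $|\xi|\le\rho$. The total mass of $u_+$ is $\sim R^2$. So
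for a small absolute constant $c$, half of it lies in $|\xi|\ge cR$, and
\[
\liminf_{t\to\infty}\|u(t)\|_{\dot H^s}\ge\|u_+\|_{\dot H^s}\gtrsim R^{1+s}.
\]
As $\|u_0\|_2\sim\|u_0\|_{\dot H^s}\sim R$, \eqref{main} fails for $\gamma<s$.
\end{enumerate}

\section{Proof of global well-posedness in $B^0_{2,q}$, $2\le q<8$}\label{S5}

We write $X=X^q$, $Y=Y^q$ and
$\mathcal IG=-i\int_{t_0}^te^{i(t-t')\Delta}G(t')\,dt'$. By \eqref{V4},
$\|u\|_Y\lesssim\|u\|_X$. There are again four steps.

\begin{enumerate}
\item \textbf{Local theory}. On any interval we have
\begin{equation}\label{tri}
\|\mathcal I(f_1\bar f_2f_3)\|_X\lesssim
\prod_{j=1}^3\|f_j\|_X^{1/2}\|f_j\|_Y^{1/2}.
\end{equation}
To see this, consider dyadic pieces with frequencies $L_1\le L_2\le L_3$, in any
order, and output frequency $L$. Then $L\lesssim L_3$, and either $L\sim L_3$ or
$L_2\sim L_3$. In \eqref{dual}, pair the pieces at $L_1$ and $L_3$, and pair the
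free wave with the piece at $L_2$. By \eqref{V2} the $V$ norm of the output is
bounded by $(L_1/L_3)^{1/4}(L/L_3)^{1/4}$ times the product of the three $V$
norms. It is also bounded by the product of the three $L^4$ norms. Take the
geometric mean, sum in $L_1,L_2$, and use Young's inequality in $L,L_3$. This
proves \eqref{tri}, and the convergent sum defines the Duhamel term on $X$.

Let $\|u_0\|_{B^0_{2,q}}\le R$, and let $\delta$ be small in terms of $R$. On a
short interval $\|e^{it\Delta}u_0\|_Y\le\delta$, because $q<\infty$. By
\eqref{tri} the Duhamel map is a contraction, for the $X$ norm, on
$\{\|u\|_X\le2R,\ \|u\|_Y\le2\delta\}$. Subdivision into intervals with small
$Y$ norm gives uniqueness and continuous dependence on compact subintervals of
the lifespan. If $u\in X([0,T))$, then $e^{-it\Delta}u(t)$ converges in
$B^0_{2,q}$ as $t\to T$. So $u$ extends if $T<\infty$, and scatters if
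$T=\infty$. It therefore suffices to bound, in $X(\R)$, the smooth solutions $u$
with data $P_{\le R}u_0$, uniformly in $R$.

\item \textbf{High frequencies}. Assume $u_0\neq0$ and put
\[
c_L=C\sum_{K\ge1}\min\{K/L,L/K\}^{1/10}\|\Pi_Ku_0\|_2 .
\]
This sequence lies in $\ell^q$ and varies as slowly as Proposition~\ref{ACL}
requires. If $C$ is large, Bernstein's inequality gives $E_L(0)\le L^2c_L^2$
whenever $c_L\le1$. By H\"older's inequality,
$\|u_{\le N}(0)\|_2^2\lesssim(\log N)^{1-2/q}$ for $N\ge2$. Since $c\in\ell^q$,
there are arbitrarily large $N$ with $c_N\le(\log N)^{-1/q}$. Choose $\eta$ with
$q<8-2\eta$, which means $1-\frac2q<\frac{6-2\eta}q$. Then
Proposition~\ref{ACL} applies for some $N$ independent of $R$.

From now on, constants may depend on $u_0$ and $N$, but not on $R$. Put
$l=u_{\le N}$ and $w=u_{\le8N}$. We have
\[
\sup_t\|w\|_2+\|u-l\|_{X(\R)}\le C_1 .
\]
Moreover the norms $\|u_L\|_{4,\R}$, $L>N$, are dominated by a fixed $\ell^q$
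sequence. So for each $\delta>0$ we can cut $\R$ into $O_\delta(1)$ intervals
$I$ with $\|u-l\|_{Y(I)}\le\delta$.

\item \textbf{Bootstrap}. We have $iw_t+\Delta w=F(w)+G$, where
\[
G=P_{\le8N}\big(F(u)-F(l)\big)-\big(F(w)-F(l)\big).
\]
Let $I'=[t_0,t_1]\subset I$ and suppose that $\|u\|_{X(I')}\le2C_2$. Each term
of $G$ contains $u-l$ or $P_{\le8N}(u-l)$, and $G$ has bounded spectrum. So
\eqref{tri} gives $\|\mathcal IG\|_{V(I')}\lesssim\delta^{1/2}C_2^{5/2}$. The
function $\tilde u=w-\mathcal IG$ solves \eqref{NLS} with the error
$F(w)-F(\tilde u)$, whose $L^{4/3}$ norm tends to $0$ with $\delta$. If $\delta$
is small in terms of $C_2$, Propositions~\ref{Stab} and \ref{Dod} give
$\|w\|_{4,I'}\le C_*(C_1)+1$. By the Duhamel formula and the Strichartz
estimate, $\|w\|_{V(I')}$ is then bounded independently of $C_2$. Hence
$\|u\|_{X(I')}\le C_2$, if $C_2$ was chosen large. By continuity in $t_1$,
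$\|u\|_{X(I)}\le C_2$.

\item \textbf{Accounting}. Adding the bounds on the $O_\delta(1)$ intervals
gives the required bound in $X(\R)$. This proves Theorem~\ref{T2}.
\end{enumerate}

\section{Proof of the almost conservation law}\label{S6}

By scaling and time reversal we take $N=1$ and $t\ge0$. Put
\[
n=\lceil52/\eta\rceil+2,\qquad K_0=B^{-4n-3}.
\]
We only use frequencies $\ge K_0$. Implicit constants may depend on $\eta$, hence
on $K_0$, and $\eps_0$ is small in terms of these constants. Put $c_L=\eps$ for
$L<1$, and
\[
D_L=1+D/L,\qquad\delta_L=c_L^2D_L .
\]
Since $c_L^2/L\lesssim\eps^2$, we have $\delta_L\lesssim c_L^2+\eps^\eta$. In
particular $\delta_L\le1$, and $\delta_L\lesssim\eps^\eta$ when $L\le1$.

Translations are handled by the maximal function
$\M_Lf(x)=\sup_y\jap{Ly}^{-10}|f(x+y)|$. If $f$ has spectrum in
$|\xi|\lesssim L$, then
\begin{equation}\label{Peetre}
(\M_Lf)^r\lesssim L^2\jap{L\,\cdot}^{-10r}*|f|^r,\qquad r=2,4.
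\end{equation}
Also $\M_L(Af)\lesssim\M_Lf$ for every multiplier $A$ at scale $L$. We put
\[
a_L=\M_Lu_{\le L},\qquad b_L=\M_Lu_L,\qquad
g_L=L^{-1}\big(\M_L\nabla u_{\le L}+a_L^2\big),\qquad
\tilde b_H=\sum_{H/8\le L\le H}b_L .
\]
Once a frequency $L$ is fixed, we abbreviate
\begin{gather*}
U=u_{\le B^2L},\qquad l=u_{\le L/B^2},\qquad h=U-l,\\
a=a_{B^2L},\qquad b=\sum_{L/B^2<H\le B^2L}b_H,\qquad
b^+=\sum_{L/B<H\le B^2L}b_H,
\end{gather*}
and we define three functions of time:
\begin{align*}
W_L^2&=\int\jap{Ly}^{-20}\big\|\nabla(h\,\overline{h^y})\big\|_2^2\,dy,\\
\lambda_L&=\|ab\|_2\big(\|g_{L/B^2}b^+\|_2+W_L\big)+L^{-2}\|b\|_6^6
+\sum_{H>B^2L}\|a_H\tilde b_H\|_2\|g_{4L}\tilde b_H\|_2,\\
\lambda_L'&=\|ab\|_2^2+\sum_{H>B^2L}\|a_H\tilde b_H\|_2\|a_{4L}\tilde b_H\|_2 .
\end{align*}
The quantity that we control is
\[
Z_L(I)=c_L^{-2}\int_I\lambda_L\,dt+M^{-1}\int_I\lambda_L'\,dt
+\delta_L^{-1}\|u_L\|_{4,I}^4 .
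\]
It is additive in $I$. Our bootstrap hypothesis on $J=[0,T]$ is
\begin{equation}\label{BH}
\sup_J\|u_{\le1}\|_2^2\le2M,\qquad \sup_JE_L\le2L^2c_L^2,\qquad Z_L(J)\le1
\qquad(L\ge1).
\end{equation}
It holds for small $T$. Since $u$ is smooth, $E_L/(Lc_L)^2$ and $Z_L$ tend to
$0$ as $L\to\infty$, locally uniformly in time. So it suffices to improve the
constants in \eqref{BH}, which we assume from now on.

For all $L\ge K_0$, \eqref{BH} and Bernstein's inequality give, on $J$,
\begin{equation}\label{fixed}
E_L\lesssim L^2c_L^2,\quad\|u_L\|_2\lesssim c_L,\quad
\|b_L\|_\infty\lesssim Lc_L,\quad
\|a_L\|_\infty\lesssim L^{1/2}E_L^{1/4}\lesssim Lc_L^{1/2}.
\end{equation}
In particular $\|a_L\|_\infty\le L$. We use the following pointwise bounds
freely:
\[
b_L\lesssim a_L,\qquad b_L\lesssim g_{2L},\qquad g_L\lesssim a_L,\qquad
a_L\le a_K+\sum_{K<H\le L}b_H\quad(K\le L),
\]
and $a_K\lesssim a_L$, $g_K\lesssim g_L$ if $K\le L\lesssim K$. They imply
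$W_L\lesssim\|b\|_4^2\lesssim\|ab\|_2$ and $\lambda_L\lesssim\lambda_L'$.

We estimate the sources of two kinds of waves. The first is $w=u_{\le L}$, with
\[
\iota=1,\qquad G=P_{\le L}F(u)-F(w).
\]
For the second, use a smooth angular partition of unity to write $P_L$ as a sum
of four multipliers $A$ with real symbols. Each is supported where
$\xi\cdot\mathbf e\ge|\xi|/2$, for one of the four coordinate directions
$\mathbf e$. The equation for $v=Au$ contains the term $l^2A\bar u$, which is
too large. We remove it by the normal form
\[
v^\sharp=v-\tfrac12l^2\psi,\qquad\psi=\Delta^{-1}A\bar u .
\]
Since $(i\partial_t+\Delta)\bar u=2\Delta\bar u-\overline{F(u)}$, we find
$iv^\sharp_t+\Delta v^\sharp=G^\sharp$, where
\begin{equation}\label{Gsharp}
\begin{split}
G^\sharp={}&AF(u)-l^2A\bar u-\psi\,\nabla l\cdot\nabla l
-2l\,\nabla l\cdot\nabla\psi\\
&+\tfrac12l^2\Delta^{-1}A\overline{F(u)}-l\psi\,P_{\le L/B^2}F(u).
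\end{split}
\end{equation}
Here $\iota=0$. By \eqref{fixed}, $\|v^\sharp\|_2\lesssim c_L$ and
$\M_L(v^\sharp-v)\lesssim c_Lb_L$. Summing over $A$ and absorbing, we get
\begin{equation}\label{equiv}
b_L\sim\sum_A\M_Lv^\sharp .
\end{equation}

The proof rests on three lemmas.

\begin{lem}[Sources]\label{Lsource}
Let $L\ge B^{-4n}$ and let $\beta$ be a weight at scale $L$. At each time in
$J$,
\begin{align}
L^{-2}\Big|\int\beta S^e(w)\Big|+\Big|\int\beta S^m(v^\sharp)\Big|
+L^{-1}\Big|\int\beta S^p(v^\sharp)\Big|&\lesssim\lambda_L,\label{good}\\
\Big|\int\beta S^m(w)\Big|+L^{-1}\Big|\int\beta S^p(w)\Big|
&\lesssim\lambda_L'.\label{rough}
\end{align}
\end{lem}

\begin{lem}[Improvement]\label{Limp}
Let $B^{-4n}\le K_*\le1$ and $I\subset J$. Suppose that $Z_L(I)\le1$ for all
$L\ge K_*$. Then for all $L\ge B^4K_*$
\[
Z_L(I)\lesssim\delta_L^{1/2},\qquad\|u_L\|_{V(I)}\lesssim c_LD_L .
\]
\end{lem}

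\begin{lem}[Crude bound]\label{Lcrude}
For $B^{-4n}\le L\le1$ we have $Z_L(J)\lesssim\eps^{-26}$.
\end{lem}

We first show that they imply Proposition~\ref{ACL}. Put
$\Sigma_j(I)=\sum_{B^{-4j}\le L\le1}Z_L(I)$. For $1\le j<n$, cut $J$ into at
most $1+\Sigma_{j+1}(J)$ intervals on which $\Sigma_{j+1}\le1$.
Lemma~\ref{Limp} applies on each of them, and gives
\[
\Sigma_j(J)\lesssim\eps^{\eta/2}\big(1+\Sigma_{j+1}(J)\big).
\]
By Lemma~\ref{Lcrude} and the choice of $n$,
\[
\Sigma_1(J)\lesssim\eps^{\eta/2}+\eps^{(n-1)\eta/2-26}\lesssim\eps^{\eta/2}.
\]
So Lemma~\ref{Limp} applies on all of $J$, with $K_*=B^{-4}$. It gives
$Z_L(J)\lesssim\delta_L^{1/2}$ for $L\ge1$, and the required $V$ bounds. Finally,
\eqref{mass}, \eqref{en} and Lemma~\ref{Lsource} with $\beta=1$ give
\[
|E_L(t)-E_L(0)|\lesssim\delta_L^{1/2}L^2c_L^2,\qquad
\big|\|u_{\le1}(t)\|_2^2-\|u_{\le1}(0)\|_2^2\big|\lesssim\delta_1^{1/2}M .
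\]
For small $\eps_0$ this improves \eqref{BH}, and the proposition follows.

\subsection{Proof of Lemma \ref{Lsource}}

We divide each source by the power of $L$ shown in the statement.

\emph{Step 1: very high frequencies.} Write $F(u)-F(U)$ as the sum, over
$H>B^2L$, of $F(u_{\le H})-F(u_{\le H/2})$. Each term of this difference has a
factor $u_H$ or $\bar u_H$. If both other factors are replaced by
$u_{\le H/16}$, the product has spectrum in $|\xi|\ge H/4$. Hence, for every
multiplier $A'$ supported in $|\xi|\le2L$,
\begin{equation}\label{far}
A'F(u)=A'F(U)+\sum_{H>B^2L}A'f_H,\qquad|f_H|\lesssim a_H\tilde b_H^2 .
\end{equation}
Replace $F(u)$ by $F(U)$ in $G$ and $G^\sharp$. Up to conjugation, each
resulting error has the form $\int\beta z\,A'f_H$, with $A'$ a multiplier at
scale $L$. In \eqref{good}, $z$ contains one of the factors
\[
L^{-1}\nabla w,\quad L^{-2}\Delta w,\quad L^{-2}F(w),\quad v^\sharp,\quad
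L^{-1}\nabla v^\sharp ,
\]
and its other factors are bounded, by \eqref{fixed}. Thus
$|z(x+y)|\lesssim\jap{Ly}^{20}g_{4L}(x)$. In \eqref{rough} the same holds with
$a_{4L}$ in place of $g_{4L}$. Moving $A'$ onto $\beta z$, we bound the errors
by the sums over $H$ in $\lambda_L$ and $\lambda_L'$.

\emph{Step 2: two large frequencies.} What remains is a sum of gauge invariant
expressions in $U$, of degree $4$, $6$ or $8$, with smooth symbols. We
symmetrize each symbol in the unconjugated variables and in the conjugated
variables. After a harmless cutoff, such an expression is a superposition of
products of translates, with a Schwartz kernel at scale $1/L$.

If $U$ has spectrum in $|\xi|\le L/4$, then $G=0$ and $v^\sharp=0$. So the
symbols vanish when all frequencies are at most $L/4$. The weight $\beta$
restricts the alternating sum $\zeta$ of the frequencies to $|\zeta|\le L/B$.
Hence at least two frequencies must exceed $2L/B$. Writing
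$U=u_{\le L/B}+h^+$, we need only keep terms with at least two factors $h^+$.

The quartic terms are therefore $O(\int a^2b^2)$, which proves \eqref{rough}. By
\eqref{fixed}, the terms of degree $6$ and $8$ in \eqref{good} are bounded by
\[
L^{-2}\int a^4(b^+)^2\lesssim\|g_{L/B^2}b^+\|_2^2+L^{-2}\|b\|_6^6
\lesssim\lambda_L .
\]

\emph{Step 3: the quartic terms in \eqref{good}.} Let
$m(\xi_1,\xi_2,\xi_3,\xi_4)$ be the symbol of one of them, with $\xi_2,\xi_4$ the
conjugated variables. It has two further properties, which we check on
trigonometric polynomials $U$.

\begin{enumerate}[(a)]
\item \emph{$m=0$ if $\xi_1=\xi_2=\xi_3=\xi_4$.} Let $U$ be a plane wave. Then
$w$ and $G$ are real multiples of $U$, so the quartic part of $S^e(w)$ vanishes.
If $v\ne0$, then $l=0$, and the cubic part of $G^\sharp$ is a real multiple of
$v$. So the quartic parts of $S^m(v^\sharp)$ and $S^p(v^\sharp)$ vanish. They
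also vanish if $v=0$.

\item \emph{$m=0$ if two of the $\xi_j$ vanish.} Let $U=\alpha+\varrho$ with
$\alpha$ constant. We must show that there is no term quadratic in $\varrho$. We
have $G=O(\varrho^2)$ and $\nabla w,\Delta w=O(\varrho)$, which settles $S^e$.
By \eqref{Gsharp}, the cubic part of $G^\sharp$ is
$2|\alpha|^2v+O(\varrho^2)$. A constant real potential contributes neither to
$S^m$ nor to $S^p$.
\end{enumerate}

Now expand $U=l+h$. Terms with three or four factors $l$ vanish by Step~2. There
are three other cases.

\begin{itemize}
\item \textbf{Case 1}: two factors $l$. By Step~2 we may replace both factors
$h$ by $h^+$. By (b) and Taylor's formula, we may place $L^{-1}\nabla$ on one of
the factors $l$. The term is $O(\int g_{L/B^2}\,a\,(b^+)^2)=O(\lambda_L)$.

\item \textbf{Case 2}: one factor $l$, say with frequency $\xi_1$. We have
\[
\xi_3-\xi_4=\zeta-\xi_1+\xi_2,\qquad \xi_3-\xi_2=\zeta-\xi_1+\xi_4 .
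\]
If both differences are at most $L/20$, then all $|\xi_j|\le L/4$, and $m=0$. So
we may multiply $m$ by $1-\chi(40(\xi_3-\xi_4)/L)\,\chi(40(\xi_3-\xi_2)/L)$. It
then becomes a combination, with smooth coefficients, of $(\xi_3-\xi_4)/L$ and
$(\xi_3-\xi_2)/L$. Each of these places $L^{-1}\nabla$ on a product of a
translate of $h$ and a translate of $\bar h$. The other two factors are
controlled by $ab$. By the Cauchy--Schwarz inequality the term is
$O(W_L\|ab\|_2)$.

\item \textbf{Case 3}: no factor $l$. By (a) and Taylor's formula, $m$ is a
smooth combination of $(\xi_1-\xi_2)/L$, $(\xi_2-\xi_3)/L$ and
$(\xi_3-\xi_4)/L$. As in Case~2, the term is $O(W_L\|ab\|_2)$. \qed
\end{itemize}

\subsection{The bilinear estimates}\label{Sbil}

\begin{lem}\label{Lbil}
Assume the hypotheses of Lemma~\ref{Limp}. Let $K\ge K_*$, $H\ge BK_*$ and
$\|f\|_2\le1$. If $K\le H/B$, then
\begin{equation}\label{bil1}
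\|g_Kb_H\|_{2,I}^2\lesssim\frac KHc_K^2c_H^2,\qquad
\|b_HP_{\le K}e^{it\Delta}f\|_{2,I}^2\lesssim\frac KHc_H^2 .
\end{equation}
If $K\le B^4H$, then
\begin{equation}\label{bil2}
\|a_Kb_H\|_{2,I}^2\lesssim\frac{D+K}Hc_H^2,\qquad
\|a_KP_He^{it\Delta}f\|_{2,I}^2\lesssim\frac{D+K}H .
\end{equation}
\end{lem}

\begin{proof}
First let $K\le H/B$, and put $w=u_{\le K}$. We pair a slow density $\sigma$ with
a fast density $\rho$. The choices, and their sizes, are
\begin{gather*}
(\sigma,\mu_\sigma)=(e(w),K^2c_K^2),\quad(|P_{\le K}e^{it\Delta}f|^2,1),\quad
\text{or, if $K\le1$, }(|w|^2,M);\\
(\rho,\mu_\rho)=(|v^\sharp|^2,c_H^2)\quad\text{or}\quad(|Ae^{it\Delta}f|^2,1).
\end{gather*}
Here $A$ and $v^\sharp$ belong to the frequency $H$. By symmetry we take
$\mathbf e=(1,0)$. Let $j^\sigma,j^\rho$ be the first components of the fluxes
in \eqref{mass} and \eqref{en}, and let $S^\sigma,S^\rho$ be the sources. The
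function
\[
\Phi=\iint\Gamma_K(y_1-x_1)\sigma(x)\rho(y)\,dx\,dy=O(\mu_\sigma\mu_\rho)
\]
satisfies
\begin{align*}
\Phi'={}&\iint k_K(y_1-x_1)\big(\sigma(x)j^\rho(y)-j^\sigma(x)\rho(y)\big)\\
&+\iint\Gamma_K(y_1-x_1)\big(S^\sigma(x)\rho(y)+\sigma(x)S^\rho(y)\big).
\end{align*}
Since $Z_K(I),Z_H(I)\le1$, Lemma~\ref{Lsource} shows that the time integral of
the second line is $O(\mu_\sigma\mu_\rho)$.

Put $\omega_K=\omega(K(y_1-x_1)/B)$, and write $\rho=|z|^2$. For fixed $x$, the
function $\omega_Kz$ has spectrum in $\xi_1\ge H/8$. Hence
\[
\int\omega_K^2j^\rho\,dy=2\im\int\overline{\omega_Kz}\,\partial_1(\omega_Kz)\,dy
\ge\frac H4\int\omega_K^2\rho\,dy .
\]
Now fix $y$. If $z'$ has spectrum in $|\xi|\le2K$, then
$\|\omega_K\nabla z'\|_2\lesssim K\|\omega_Kz'\|_2$, because $\omega_Kz'$ has
spectrum in $|\xi|\le3K$ and $|\omega'|\lesssim\omega$. We apply this to $w$, to
$\nabla w$ and to the slow free wave, and we use
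$|w|^3|\nabla w|\le Ke(w)$. For each choice of $\sigma$ we get
\[
\Big|\int\omega_K^2j^\sigma\,dx\Big|\le C_0K\int\omega_K^2\sigma\,dx ,
\]
with $C_0$ absolute and independent of $B$. We fix
$B\ge\max\{2^{10},8C_0\}$. With
$\sigma^\flat(y)=\int k_K(y_1-x_1)\sigma(x)\,dx$, we conclude that
\begin{equation}\label{flux}
\int_I\!\int\sigma^\flat\rho\,dy\,dt\lesssim H^{-1}\mu_\sigma\mu_\rho .
\end{equation}
As $\sigma^\flat(y+y')\lesssim\jap{Ky'}^4\sigma^\flat(y)$, \eqref{Peetre} allows
us to replace $\rho$ by $(\M_Hz)^2$.

By \eqref{Peetre}, and by
$\sup_{x_2}|w|^2\le2\|w\|_{L^2_{x_2}}\|\partial_2w\|_{L^2_{x_2}}$, we also have
\[
g_K^2\lesssim K^{-1}e(w)^\flat,\qquad
|P_{\le K}e^{it\Delta}f|^2\lesssim K\big(|P_{\le K}e^{it\Delta}f|^2\big)^\flat,
\qquad a_K^2\lesssim\big((|w|^2)^\flat\,e(w)^\flat\big)^{1/2}.
\]
Insert these in \eqref{flux}, sum over $A$, and use \eqref{equiv}. We obtain
\eqref{bil1}. By the Cauchy--Schwarz inequality and $M^{1/2}\eps=D$, we also
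obtain
\[
\|a_{K_*}b_H\|_{2,I}^2\lesssim DH^{-1}c_H^2 .
\]
This bound, and the first bound in \eqref{bil1}, remain true with $b_H$ and
$c_H$ replaced by $P_He^{it\Delta}f$ and $1$.

For \eqref{bil2}, write $a_K\le a_{K_*}+\sum_{K_*<K'\le K}b_{K'}$. If
$2K'\le H/B$, use $b_{K'}\lesssim g_{2K'}$ and \eqref{bil1}. The resulting sum
is geometric. Otherwise $K'\sim H\sim K$, and
$\|b_{K'}\|_{4,I}^4\lesssim\delta_H$ because $Z_{K'}(I)\le1$. Hence
$\|b_{K'}b_H\|_{2,I}^2\lesssim\delta_H=D_Hc_H^2$. By the Strichartz estimate,
$\|b_{K'}P_He^{it\Delta}f\|_{2,I}\lesssim1$.
\end{proof}

\subsection{Proof of Lemma \ref{Limp}}

Fix $L\ge B^4K_*$. By Lemma~\ref{Lbil} and \eqref{fixed},
\[
\|ab\|_{2,I}\lesssim\delta_L^{1/2},\qquad
\|g_{L/B^2}b^+\|_{2,I}\lesssim c_L^2,\qquad
L^{-2}\|b\|_{6,I}^6\lesssim c_L^2\delta_L .
\]
For $H>B^2L$ the same lemma gives
\begin{gather*}
\|a_H\tilde b_H\|_{2,I}\lesssim D_L^{1/2}c_H,\qquad
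\|g_{4L}\tilde b_H\|_{2,I}\lesssim(L/H)^{1/2}c_Lc_H,\\
\|a_{4L}\tilde b_H\|_{2,I}\lesssim(L/H)^{1/2}D_L^{1/2}c_H .
\end{gather*}
All the sums over $H$ converge, since $c_H\le(H/L)^{1/10}c_L$.

We turn to $W_L$. The function $h$ is a finite sum of waves $v=Au$, at
frequencies $H\in(L/B^2,B^2L]$. By \eqref{good} and $Z_H(I)\le1$,
Proposition~\ref{PV} applies to any two of the corresponding $v^\sharp$. We use
it at the smaller of their two frequencies, with $\mu=c_L^2$. To return from
$v^\sharp$ to $v$, note that
\[
|v^\sharp-v|+L^{-1}|\nabla(v^\sharp-v)|\lesssim L^{-1}g_{H/B^2}b_H .
\]
The right side has $L^2(I\times\R^2)$ norm $O(L^{-1}c_L^2)$, by \eqref{bil1}.
The other factor, and $L^{-1}$ times its gradient, are $O(Lc_L)$ in $L^\infty$.
Thus $\|\nabla(h\,\overline{h^y})\|_{2,I}\lesssim L\jap{Ly}^2c_L^2$, and
$\int_IW_L^2\,dt\lesssim c_L^4$. Altogether,
\[
\int_I\lambda_L\,dt\lesssim\delta_L^{1/2}c_L^2,\qquad
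\int_I\lambda_L'\,dt\lesssim\delta_L .
\]

Finally, let $\phi=P_Le^{it\Delta}f$ with $\|f\|_2\le1$. We have $P_LF(l)=0$ and
$|F(U)-F(l)|\lesssim a^2b$. So by \eqref{far}, for $I'\subset I$,
\[
\Big|\int_{I'}\!\int F(u)\bar\phi\Big|\lesssim\|a\phi\|_{2,I}\|ab\|_{2,I'}
+\sum_{H>B^2L}\|\tilde b_H\phi\|_{2,I}\|a_H\tilde b_H\|_{2,I'} .
\]
By Lemma~\ref{Lbil}, $\|a\phi\|_{2,I}\lesssim D_L^{1/2}$ and
$\|\tilde b_H\phi\|_{2,I}\lesssim(L/H)^{1/2}c_H$. So \eqref{dual} gives
$\|u_L\|_{V(I)}\lesssim c_LD_L$. Then \eqref{V4} gives
$\|u_L\|_{4,I}^4\lesssim\delta_L^2$. Hence $Z_L(I)\lesssim\delta_L^{1/2}$. \qed

\subsection{Proof of Lemma \ref{Lcrude}}\label{Scrude}

By \eqref{BH}, Lemma~\ref{Lbil} is available with $K_*=1$ and $I=J$.

\emph{Step 1: the Morawetz estimate.} Let $w=u_{\le B^3}$, and let
$\phi=P_{\le1}e^{it\Delta}f$ with $\|f\|_2\le1$. By \eqref{BH} and
\eqref{rough}, Proposition~\ref{PV} applies to $(w,w)$ and $(w,\phi)$, with
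$\mu=M$. By Minkowski's inequality,
\begin{equation}\label{Mor}
\big\|\nabla(z\,\overline{\tilde z^{\,y}})\big\|_{2,J}\lesssim\jap y^2M
\end{equation}
whenever $z$ is a fixed multiplier at scale $1$ applied to $w$, and $\tilde z$
is either of the same kind or equal to $\phi$.

\emph{Step 2: an $L^4$ bound.} For $j\ge0$ put $r_j=(1+2^{-j})K_0/4$, and let
$Q_j$ be the sharp projection to $|\xi|\ge r_j$. Put
\[
v_j=Q_ju_{\le1},\qquad y_j=\|v_j\|_{4,J}^4 .
\]
By \eqref{BH}, $\sup_J\|v_j\|_2\lesssim\eps$. By Bernstein's inequality,
$\sup_jy_j<\infty$. We test the equation of $v_j$ against a free wave. This
leads to $\int_{I'}\int F(u)\bar\phi$, with $\phi$ as in Step~1 and with
spectrum in $|\xi|\ge r_j$. Use \eqref{far} with $L=1$, so that
$U=u_{\le B^2}$. By Lemma~\ref{Lbil}, the terms $f_H$ satisfy a bound of the
form \eqref{dual}, with total size $O(1)$.

Let $\tau=(r_j-r_{j+1})/4\sim2^{-j}$, and let $\kappa$ be the kernel of
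$P_{\le\tau}$. We have
\[
F(U)=U\,P_{>\tau}|U|^2+\int\kappa(y)\,U^yP_{>\tau}\big(U\,\overline{U^y}\big)dy
+\iint\kappa(y)\kappa(y')\,U^y\,\overline{U^{y+y'}}\,U^{y'}dy\,dy' .
\]
In the pairing of the first two terms with $\bar\phi$, only frequencies
$\ge\tau$ of $U\bar\phi$ and $U^y\bar\phi$ contribute. So \eqref{Mor} applies to
both pairs, at the cost of $\tau^{-1}$ each. These terms also satisfy a bound of
the form \eqref{dual}, with total size
\[
\tau^{-2}M^2\int\jap y^4|\kappa(y)|\,dy\lesssim2^{6j}M^2 .
\]
In the third term, all three frequencies lie within $4\tau$ of the output
frequency. So we may replace $U$ by $Q_{j+1}U$, and the term contributes
$O(\|Q_{j+1}U\|_{4,I'}^3)$.

Each increment of $e^{-it\Delta}v_j$ is also $O(1)$, and
$\min\{1,x^6\}\le x^4$. Summing the squares of the increments, we get
\[
\|v_j\|_{V(J)}^2\lesssim\|Q_{j+1}U\|_{4,J}^4+2^{12j}M^4 .
\]
By \eqref{BH}, $Q_{j+1}U-v_{j+1}=U-u_{\le1}$ has $L^4(J\times\R^2)$ norm $O(1)$.
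So \eqref{V4} gives
\[
y_j\le C\eps^2\big(y_{j+1}+2^{12j}M^4\big),
\]
with $C$ independent of $j$. Since $C\eps^2\le2^{-13}$ and $(y_j)$ is bounded,
iteration gives $y_0\lesssim M^4$. Together with \eqref{BH}, this shows that
\begin{equation}\label{L4crude}
\|b_K\|_{4,J}\lesssim\|u_K\|_{4,J}\lesssim M\qquad(K\ge K_0).
\end{equation}

\emph{Step 3: conclusion.} Let $B^{-4n}\le L\le1$. We estimate the norms
$\|a_Kb_H\|_{2,J}$ that occur in $\int_J\lambda_L'\,dt$. If $H\ge B$, they are
bounded by \eqref{bil2}, where we use $a_K\lesssim a_1$ when $K<1$. The
resulting sum over large $H$ is $O(1)$, as in the proof of Lemma~\ref{Limp}.

There remain finitely many norms, with $L/B^2<H<B$ and $K\le B^2$. For these we
use
\[
a_K\lesssim a_{H/B}+\sum_{H/B<K'\le B^2}b_{K'} .
\]
By \eqref{L4crude}, $\|b_{K'}b_H\|_{2,J}\lesssim M^2$. The product
$u_{\le H/B}\overline{u_H^y}$ has spectrum in $|\xi|\ge H/4$. So \eqref{Peetre}
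and \eqref{Mor} give
\[
\|a_{H/B}b_H\|_{2,J}^2\lesssim
\int\jap y^{-20}\big\|u_{\le H/B}\overline{u_H^y}\big\|_{2,J}^2\,dy\lesssim M^2 .
\]
Therefore $\int_J(\lambda_L+\lambda_L')\,dt+\|u_L\|_{4,J}^4\lesssim M^4$. Since
$\delta_L\ge\eps^2$ and $M\le\eps^{-6}$, we conclude that
$Z_L(J)\lesssim\eps^{-26}$. \qed

\end{document}
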